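# Sharp Hölder exponents for pathwise uniqueness in the stochastic heat equation with stable noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\Delta u+b(u)+\sigma(u)\dot L$ on $\mathbb R^d$, where $\dot L$ is $\alpha$-stable space–time white noise and $1<\alpha<\min(2,1+2/d)$. For one-sided noise and nondecreasing $\sigma$, pathwise uniqueness holds when $\sigma$ is Hölder of order $\gamma_c=(1+d/2)(1-1/\alpha)$, and even uniqueness in law can fail at every smaller order. For symmetric noise, Lipschitz coefficients give uniqueness on the whole space, but no Hölder exponent below $1$ does.

## 1. Introduction

Fix $d\ge1$ and $1<\alpha<\min(2,1+2/d)$. Let $N$ be an $(\mathcal F_t)$-Poisson random measure on $(0,\infty)\times\mathbb R^d\times\mathbb R$ with intensity $dt\,dx\,\nu(dz)$, where
$$\nu(dz)=(c_+1_{z>0}+c_-1_{z<0})\,|z|^{-1-\alpha}dz,\qquad c_+>0,\quad c_-\ge0 .$$
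Put $L(dt,dx)=\int z\,\tilde N(dt,dx,dz)$, with $\tilde N$ the compensated measure. The noise is *one-sided* if $c_-=0$ and *symmetric* if $c_-=c_+$. We consider
$$\partial_tu=\Delta u+b(u)+\sigma(u)\dot L,\qquad u(0)=u_0 .\tag{1.1}$$

### Previous results

For Gaussian white noise in $d=1$, the critical Hölder exponent of $\sigma$ is $3/4$. Mytnik and Perkins [MP] proved pathwise uniqueness above it, and Mueller, Mytnik and Perkins [MMP] disproved it below. Li, Xiong and Yang [LXY] recently proved it at $3/4$. Much less was known for stable noise.

**One-sided noise.** Mytnik [My] constructed nonnegative solutions for $b=0$, $\sigma(u)=u^\gamma$ and left uniqueness open, except for uniqueness in law at $\gamma=1/\alpha$. That case is super-Brownian motion with stable branching. The best result on pathwise uniqueness is due to Yang and Zhou [YZ]. It requires $d=1$, nonnegative solutions, and a nondecreasing $\sigma$ that is Hölder of order $\gamma>2(\alpha-1)/(2-\alpha)^2$. This range is empty for $\alpha\ge3-\sqrt3\approx1.27$, and it covers super-Brownian motion for $\alpha<\sqrt5-1$. Maitra [Ma] proved uniqueness in law for $d=1$ and $1/\alpha<\gamma<1$.

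**Symmetric noise.** Jiménez [J] proved weak existence on an interval for continuous coefficients of linear growth. He raised the questions of uniqueness and strong existence.

**Lipschitz coefficients on $\mathbb R^d$.** Chong [Ch] proved existence. Uniqueness was known for linear $\sigma$ [BCL], and the general case is listed as open in [J].

### Results

Let $p_t$ and $P_t$ be the heat kernel and semigroup of $\Delta$, and let $\langle x\rangle=(1+|x|^2)^{1/2}$. Write
$$\mathcal Jf(t,x)=\int_0^t\!\!\int p_{t-s}(x-y)f(s,y)\,dy\,ds,\qquad \mathcal IH(t,x)=\int_0^t\!\!\int p_{t-s}(x-y)H(s,y)\,L(ds,dy).$$
For a time horizon $T$, put
$$\|f\|_{r,\lambda}=\|e^{-\lambda\langle x\rangle}f\|_{L^r([0,T]\times\mathbb R^d)} .$$

Initial data are signed measures with $\int e^{-\lambda\langle x\rangle}|u_0|(dx)<\infty$ for some $\lambda$. A *solution* is a predictable field $u$ with the following two properties. For each $T$ there is $\lambda$ with $\|u\|_{1,\lambda}+\|\sigma(u)\|_{\alpha,\lambda}<\infty$ a.s., and
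$$u=P_tu_0+\mathcal Jb(u)+\mathcal I\sigma(u)\qquad \mathbb P\otimes dt\,dx\text{-a.e.}$$
No moment or sign condition is imposed. Fields that agree a.e. are identified. Define
$$\gamma_c=\Big(1+\frac d2\Big)\Big(1-\frac1\alpha\Big)\in(0,1).$$

**Theorem 1.** *Let the noise be one-sided. Let $b$ be $K$-Lipschitz, and let $\sigma$ be nondecreasing with*
$$|\sigma(u)-\sigma(v)|\le K\big(|u-v|^{\gamma_c}+|u-v|\big).$$
*Then any two solutions driven by the same noise satisfy $\mathbb E|u-v|\le e^{Kt}P_t|u_0-v_0|$ a.e. In particular, pathwise uniqueness holds.*

**Theorem 2.** *Let the noise be one-sided and let $0<\gamma<\gamma_c$. For $b=0$, $u_0=0$ and $\sigma(u)=\operatorname{sgn}(u)\min(|u|,1)^\gamma$, equation (1.1) has a nonzero solution on some stochastic basis. So both pathwise uniqueness and uniqueness in law fail.*

**Theorem 3.** *Let the noise be symmetric. There is a compactly supported $\sigma:\mathbb R\to\mathbb R$, Hölder continuous of every order less than $1$, for which pathwise uniqueness fails in (1.1) with $b\equiv1$ and $u_0=0$.*

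**Theorem 4.** *For any $c_\pm$ and any Lipschitz $b$ and $\sigma$, equation (1.1) has a pathwise unique strong solution.*

Mytnik's solutions satisfy the mild equation by [Hu]. Theorem 1 and the Yamada–Watanabe theorem [Ku] therefore give the following.

**Corollary.** *For one-sided noise, $\gamma_c\le\gamma<1$ and a finite initial measure, $\partial_tu=\Delta u+u^\gamma\dot L$ has a pathwise unique nonnegative strong solution, which is unique in law. This includes the density of super-Brownian motion with $\alpha$-stable branching whenever $\alpha\le1+2/(d+2)$, that is, $\alpha\le5/3$ when $d=1$.*

Formally, $\gamma_c$ equals $3/4$ for $(d,\alpha)=(1,2)$. For $d=0$ it is the exponent $1-1/\alpha$ of Li and Mytnik [LM] for ordinary stochastic equations. Theorem 3 has no counterpart in either setting: for an ordinary equation with symmetric stable noise, the order $1/\alpha$ suffices [Ko].

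The solution in Theorem 2 changes sign. We do not decide pathwise uniqueness among nonnegative solutions below $\gamma_c$; see [LS] for the Gaussian square-root equation.

**Sources of the methods.** Theorem 1 uses the idea of [LXY] of comparing the difference of two solutions with a linear equation that contracts in $L^1$ (see also [FP]). Here the jumps must also be split at a critical size. Theorem 4 combines Chong's truncation [Ch] with time-dependent weights as in [HL]. Theorem 2 injects mass of both signs, as [MMP] do, but replaces their cluster analysis by a doubling inequality for $\mathbb E|u|$. Theorem 3 rests on an instability: with symmetric jumps, moments of order less than one can grow.

## 2. Tools and the Lipschitz case

Constants $c,C>0$ may change from line to line. We always take predictable versions of convolutions. Fix $q$ with $\alpha<q<\min(2,1+2/d)$, so close to $\alpha$ that
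$$d(q-\alpha)\le\theta/2,\qquad\text{where }\theta:=1-d(q-1)/2\in(0,1).$$
We often use the bound
$$\int p_t(x)^re^{\lambda|x|}dx\le Ct^{-d(r-1)/2},\qquad r\ge1,\ t\le T.\tag{2.1}$$
Parabolic scaling shows that $(\mathcal IH)(\tau s,\sqrt\tau x)$ is the stochastic convolution of $\tau^{1-\gamma_c}H(\tau s,\sqrt\tau x)$ against a noise with the same law.

For predictable $H$, put $M_t=\int_0^t\!\int H\,dL$. We call $A_t=\int_0^t\!\int|H|^\alpha$ the *clock* of $M$. The following facts are standard.

* **(F1)** $\mathbb P(\sup_{s\le t}|M_s|>\ell)\le C\ell^{-\alpha}\mathbb EA_t$ [Ba]. If $\mathbb EA_t<\infty$, then $M$ is a martingale and $\mathbb E|M_t|^r\le C_r(\mathbb EA_t)^{r/\alpha}$ for $0<r<\alpha$.
* **(F2)** $\mathbb E|\int F\,d\tilde N|^q\le C\,\mathbb E\int|F|^q\,dt\,dx\,d\nu$ for predictable $F$, by the Burkholder–Davis–Gundy inequality.
* **(F3)** Suppose $H\ge0$ or the noise is symmetric. Then, on an extension of the space, $M_t=Z_{A_t}$. Here $Z$ is a centred stable process with Lévy measure $\nu$, in a filtration for which each $A_t$ is a stopping time [RW, Ka]. This holds because the jumps of $M$ have compensator $dA_t\,\nu(dz)$.

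By (F1) and the $L^\alpha$ modulus of continuity of the heat kernel, if $|H|\le1$ and $t,t'\le T$, then
$$\mathbb E|\mathcal IH(t,x)-\mathcal IH(t',x')|\le C(|t-t'|+|x-x'|)^c.\tag{2.2}$$

**Lemma 2.1.** *We have $\|\mathcal Jf\|_{q,\lambda}\le C\|f\|_{1,\lambda}$, and*
$$\mathbb P(\|\mathcal IH\|_{q,\lambda}>\ell)\le C\ell^{-\alpha}\,\mathbb E\|H\|_{\alpha,\lambda}^\alpha,\qquad \mathbb P\big(\|\mathcal IH\|_{q,\lambda}>\ell,\ \|H\|_{\alpha,\lambda}\le a\big)\le C(a/\ell)^\alpha .$$
*Consequently every solution satisfies $\|u\|_{q,\lambda}<\infty$ a.s. for some $\lambda$.*

*Proof.* The bound on $\mathcal Jf$ follows from Minkowski's inequality and (2.1). So does the finiteness of $\|P_tu_0\|_{q,\lambda}$.

Put $m=\ell^{-\alpha}\mathbb E\|H\|^\alpha_{\alpha,\lambda}$. Call an atom $(s,y,z)$ of $N$ large if $|zH(s,y)|e^{-\lambda\langle y\rangle}>\ell$. The expected number of large atoms is $Cm$. Their compensator contributes a term $\mathcal Jf$ with $\mathbb E\|f\|_{1,\lambda}\le C\ell m$. By (F2) and (2.1), the compensated remaining atoms contribute a field $Y$ with $\mathbb E\|Y\|^q_{q,\lambda}\le C\ell^qm$. Markov's inequality gives the first probability bound. The second follows by stopping when the running norm of $H$ exceeds $a$. ∎

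**Lemma 2.2.** *Let $w=w^0+\mathcal JB+\mathcal IH$, where $|B|,|H|\le V|w|$ for a constant $V\ge1$, and $\|w\|_{q,\lambda}<\infty$ a.s. For $k\ge1$ put $\mu=(C_1V^qk^{q-\alpha})^{2/\theta}$, where $C_1$ is a large constant independent of $V$ and $k$. Then for all $a>0$,*
$$\mathbb P\big(\|w\|_{q,\lambda+T}>ke^{\mu T}a,\ \|w^0\|_{q,\lambda}\le a\big)\le C/k .$$

*Proof.* Delete the atoms of $N$ with $|z|>k\langle x\rangle^d$, but keep their compensator, which is a bounded drift. Let $\mathcal I^k$ be the resulting convolution and let $\zeta_k$ be the time of the first deleted atom. Since $\int\langle x\rangle^{-d\alpha}dx<\infty$, we have $\mathbb P(\zeta_k\le T)\le Ck^{-\alpha}$.

Define
$$\varpi(t,x)=e^{-q(\lambda+t)\langle x\rangle-q\mu t},\qquad [f]^q=\mathbb E\int_0^T\!\!\int|f|^q\varpi .$$
For $s\le t$ we have $\varpi(t,x)\le\varpi(s,y)\,e^{C|x-y|}e^{-(t-s)(\langle y\rangle+\mu)}$. The truncated Lévy measure at $y$ has $q$-th moment at most $Ck^{q-\alpha}\langle y\rangle^{\theta/2}$. Also,
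$$\langle y\rangle^{\theta/2}\int_0^\infty t^{\theta-1}e^{-t(\langle y\rangle+\mu)}dt\le C\mu^{-\theta/2}.$$
So (F2), Jensen's inequality and (2.1) give
$$[\mathcal Jf]^q+[\mathcal I^kf]^q\le Ck^{q-\alpha}\mu^{-\theta/2}[f]^q\le(4V)^{-q}[f]^q.\tag{2.3}$$

Let $\zeta$ be the minimum of $T$, $\zeta_k$, and the first times at which the running $\|\cdot\|_{q,\lambda}$ norms of $w^0$ and $w$ exceed $a$ and $j$, respectively. Then $[w1_{t\le\zeta}]$ is finite, and (2.3) gives $[w1_{t\le\zeta}]\le a+\frac12[w1_{t\le\zeta}]$. Apply Markov's inequality and let $j\to\infty$. ∎

**Proof of Theorem 4.** By Lemma 2.1, Lemma 2.2 applies with $w^0=0$ to the difference of two solutions. Letting $a\to0$ and then $k\to\infty$ proves uniqueness.

By (2.3), the map $u\mapsto P_tu_0+\mathcal Jb(u)+\mathcal I^k\sigma(u)$ is a contraction for $[\,\cdot\,]$. The stopped estimate above shows that its fixed points for $k<k'$ agree before $\zeta_k$. Almost surely $\zeta_k>T$ for all large $k$, so these fixed points paste to a strong solution. ∎

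The same proof allows bounded coefficients that depend on $(t,x)$ and are uniformly Lipschitz in $u$. It also allows a sum of two independent noise terms. In all these cases the solution is a measurable function of the data and the noise. If the data and coefficients do not depend on $x$, it is stationary in $x$.

Both counterexamples use the next lemma.

**Lemma 2.3.** *Let $\sigma_n\to\sigma$ uniformly, where $\sigma$ is bounded and uniformly continuous. For $i=1,2$, let $a_n^i(t)$ be deterministic $1$-Lipschitz functions converging to the same limit $a(t)$. Suppose that $u_n^i=a_n^i+\mathcal I\sigma_n(u_n^i)$ for a common noise $L_n$, and that*
$$\liminf_n\mathbb E|u_n^1-u_n^2|(t_*,0)>0\quad\text{for some }t_*>0.$$
*Then $u=a+\mathcal I\sigma(u)$ has two distinct solutions driven by a common noise.*

*Proof.* By (F1), (2.2) and the Kolmogorov–Riesz criterion, the $u^i_n$ are tight in $L^1_{\rm loc}$. Encode $L_n$ by its values on dyadic space–time boxes. Along a subsequence, $(u_n^1,u_n^2,L_n)$ converges in law to some $(u^1,u^2,L)$.

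The independence of future noise increments from the joint past passes to the limit. Hence $L$ is a stable noise in the augmented filtration of the triple.

For a field $F$, define a step field $\Pi_jF$ on $[0,j]\times[-j,j]^d$ as follows. On each dyadic box of side $2^{-j}$, it equals the average of $F$ over the box immediately preceding it in time, and it is zero in the first time layer. Since $\Pi_ju^i\to u^i$ a.e., the limits have predictable versions.

Let $\varphi\in C_c((0,\infty)\times\mathbb R^d)$ and $\psi(s,\cdot)=\int_s^\infty P_{t-s}\varphi(t,\cdot)\,dt$. Stochastic Fubini gives
$$\iint\varphi\,(u_n^i-a_n^i)=\iint F_n\,dL_n,\qquad F_n=\psi\,\sigma_n(u_n^i).$$
By (2.2), $\lim_j\limsup_n\mathbb E\iint|F_n-\Pi_jF_n|^\alpha=0$. For fixed $j$, the integral $\iint\Pi_jF_n\,dL_n$ is a finite sum, and it converges in law jointly with the triple. By (F1), the identity passes to the limit. Thus $u^1$ and $u^2$ are solutions.

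Finally, (2.2) gives a small box $Q$ around $(t_*,0)$ with $\liminf_n\mathbb E\int_Q|u^1_n-u^2_n|>0$. These integrals are uniformly integrable by (F1), so $u^1\ne u^2$. ∎

## 3. Uniqueness at the critical exponent

In Sections 3 and 4 the noise is one-sided. Let $\mathcal L^r$ be the space of predictable fields in $L^r(\mathbb P\otimes dt\otimes e^{-\lambda\langle x\rangle}dx)$ on $[0,T]$, where $\lambda>0$. The underlying measure is finite.

A subscript $\kappa$ on $\mathcal I$ or $\mathcal J$ means that $p_t$ is replaced by $e^{-\kappa t}p_t$. A superscript $E\subset(0,\infty)$ on $\mathcal I$ means that only the compensated jumps with $z\in E$ are used. By (F2) and (2.1),
$$\|\mathcal I_\kappa^EH\|_{\mathcal L^q}^q\le C\ell^{q-\alpha}(1+\kappa)^{-\theta}\|H\|^q_{\mathcal L^q}\qquad\text{if }E\subset(0,\ell].\tag{3.1}$$
Put $m_\ell=\int_\ell^\infty z\,\nu(dz)=C\ell^{1-\alpha}$.

**Lemma 3.1.** *Let $V\ge0$ be bounded and predictable. Let $g,f,J\in\mathcal L^1$ and $Vg\in\mathcal L^q$. Let $g_0$ be an $\mathcal F_0$-measurable signed measure with $\mathbb E\int e^{-\lambda\langle x\rangle}|g_0|(dx)<\infty$. If*
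$$g=P_tg_0+\mathcal Jf+\mathcal I(Vg)+\mathcal I^{(\ell,\infty)}J,$$
*then, a.e.,*
$$\mathbb E\,g_+\le P_t\,\mathbb E(g_0)_++\mathcal J\,\mathbb E\big(f_++m_\ell|J|\big).$$
*The same holds if $\mathcal I(Vg)$ is replaced by two such terms with independent noises.*

The bound does not depend on $V$.

*Proof.* For $0<\delta<R$, solve
$$k=\mathcal I^{(0,\delta]}(Vg)+\mathcal I^{(\delta,R]}(Vk)$$
in $\mathcal L^q$. After multiplying by $e^{-\kappa t}$ with $\kappa$ large, (3.1) makes this a contraction, uniformly in $\delta$. It also shows that $k\to0$ in $\mathcal L^q$ as $\delta\to0$ with $R$ fixed. The field $g'=g-k$ satisfies
$$g'=P_tg_0+\mathcal Jf+\mathcal I^{(\delta,R]}(Vg')+\mathcal I^{(R,\infty)}(Vg)+\mathcal I^{(\ell,\infty)}J .$$
All these integrals are pathwise integrals against measures.

Put $m=m_\delta-m_R$ and now take $\kappa=m\sup V$. Rewrite the equation with the damped kernel, which adds $\kappa g'$ to the source. The part of the source involving $g'$ becomes
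$$(\kappa-mV)g'\,ds\,dy+Vg'\int_{(\delta,R]}z\,N(ds,dy,dz).$$
Both coefficients of $g'$ are nonnegative. So the positive part of this measure has expectation $\kappa\,\mathbb Eg'_+\,ds\,dy$. Taking positive parts and expectations in the equation gives
$$\mathbb Eg'_+\le e^{-\kappa t}P_t\mathbb E(g_0)_++\mathcal J_\kappa(\kappa\,\mathbb Eg'_++F),\qquad F=\mathbb E\big(f_++m_\ell|J|+m_R|Vg|\big).$$
The function $P_t\mathbb E(g_0)_++\mathcal JF$ satisfies this relation with equality. By Gronwall's lemma in weighted $L^1$, it dominates $\mathbb Eg'_+$. Let $\delta\to0$ and then $R\to\infty$. With two noises, treat both terms in the same way and add the two values of $\kappa$. ∎

**Proof of Theorem 1.** Write $\gamma=\gamma_c$ and
$$w=u-v,\qquad B=b(u)-b(v),\qquad H=\sigma(u)-\sigma(v).$$
By Lemma 2.1, $\int_0^T\!\int|w|^qe^{-\lambda\langle x\rangle}<\infty$ a.s. for some $\lambda$. Let $\zeta$ be the first time this running integral exceeds $j$.

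Multiply $B$ and $H$ by $1_{t\le\zeta}$, and redefine $w=P_tw_0+\mathcal JB+\mathcal IH$. This does not change $w$ before $\zeta$. Now $B,H\in\mathcal L^q$ and $w\in\mathcal L^1$, and
$$|B|\le K|w|,\qquad Hw\ge0,\qquad|H|\le K(|w|^\gamma+|w|).$$

For $0<\varepsilon<1$, decompose $H=Vw+G$, where
$$V=\frac Hw1_{|w|>\varepsilon}\in[0,2K\varepsilon^{\gamma-1}],\qquad|G|\le2K\varepsilon^\gamma1_{0<|w|\le\varepsilon}.$$
Dominated convergence gives $\|G\|_{\mathcal L^q}=o(\varepsilon^\gamma)$ as $\varepsilon\to0$.

Choose $\ell=\varepsilon^{(1+d/2)/\alpha}$ and $\kappa=D/\varepsilon$, with $D$ a constant. The definition of $\gamma_c$ gives the two identities
$$\ell^{q-\alpha}\varepsilon^\theta=\varepsilon^{q(1-\gamma)},\qquad m_\ell=C\varepsilon^{-\gamma}.$$
By (3.1), the norm of $\mathcal I_\kappa^{(0,\ell]}$ on $\mathcal L^q$ is at most $CD^{-\theta/q}\varepsilon^{1-\gamma}$. Fix $D$ so that this is at most $\varepsilon^{1-\gamma}/(4K)$. Then the equation
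$$h=\mathcal I_\kappa^{(0,\ell]}(G+Vh)$$
has a solution with $\|h\|_{\mathcal L^q}\le C\varepsilon^{1-\gamma}\|G\|_{\mathcal L^q}=o(\varepsilon)$. The field $J=G+Vh$ therefore has norm $o(\varepsilon^\gamma)$. Hence
$$h\to0,\qquad\kappa h\to0,\qquad m_\ell J\to0\qquad\text{in }\mathcal L^1.\tag{3.2}$$

By stochastic Fubini, $h=\mathcal I^{(0,\ell]}J-\kappa\mathcal Jh$. Put $g=w-h$. Since $H=Vg+J$,
$$g=P_tw_0+\mathcal J(B+\kappa h)+\mathcal I(Vg)+\mathcal I^{(\ell,\infty)}J .$$
Lemma 3.1, applied to $g$ and $-g$, gives
$$\mathbb E|w|\le\mathbb E|h|+P_t|w_0|+\mathcal J\,\mathbb E\big(K|w|+\kappa|h|+2m_\ell|J|\big).$$
By (3.2), $\mathbb E|w|\le P_t|w_0|+K\mathcal J\mathbb E|w|$. Gronwall's lemma yields $\mathbb E|w|\le e^{Kt}P_t|w_0|$. Let $j\to\infty$ and use Fatou's lemma. ∎

## 4. Nonuniqueness below the critical exponent

Let $\gamma$ and $\sigma$ be as in Theorem 2. Let $\sigma_n$ equal $\sigma$ for $|u|\ge4^{-n}$ and be linear in between. Constants in this section do not depend on $n$. We write $u_t=u(t,\cdot)$.

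Lemma 3.1 applies to differences of solutions with bounded, nondecreasing, Lipschitz noise coefficients. It gives a comparison principle and an $L^1$ contraction. By (2.2), these hold at every $(t,x)$ with $t>0$. Multiplying by indicators of initial events gives their conditional versions.

The first step shows that mass injected at a uniform rate quickly concentrates on a sparse set.

**Lemma 4.1.** *Let $U=t+\mathcal I\sigma_n(U)$. Then $U\ge0$, $\mathbb EU(t,x)=t$, and*
$$\mathbb E\min\big(P_tU_t(0),\,t\big)\le Ct^{1+c}\qquad\text{for }2^{-n}\le t\le1 .$$

*Proof.* Nonnegativity follows by comparison with the zero solution, and the mean follows from (F1). Put $W(s,x)=t^{-1}U(ts,\sqrt tx)$ for $s\le1$. By scaling,
$$W=s+\mathcal IH,\qquad H=t^{-\gamma_c}\sigma_n(tW)\ge0 .$$
Let $\Lambda=t^{\gamma-\gamma_c}\ge1$, $\rho=e^{-\langle x\rangle}$ and $1\le a\le1/t$. On $\{W\ge1/a\}$ we have $tW\ge4^{-n}$, and therefore $H\ge\Lambda/a$.

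The martingale
$$\int_0^s\!\!\int(P_{1-r}\rho)\,H\,dL=\int W_sP_{1-s}\rho-s\int\rho,\qquad s\le1,$$
stays above $-C$. Its clock at time $1$ is at least $c\|H\|_{\alpha,1}^\alpha$. For the process $Z$ in (F3), the first passage time below $-C$ has Laplace transform $\xi\mapsto e^{-C'\xi^{1/\alpha}}$ [Be, Ch. VII]. Hence $\mathbb P(\|H\|_{\alpha,1}>a)\le C/a$.

By Lemma 2.1, outside an event of probability $C/a$ we have both $\|H\|_{\alpha,1}\le a$ and $\|W\|_{q,1}\le Ca^2$. Let $q'>2$ be the conjugate exponent of $q$. When both bounds hold, Hölder's inequality gives
$$\int_0^1\!\!\int\rho^2W\le\frac Ca+\|W\|_{q,1}\Big(\int_0^1\!\!\int\rho^\alpha1_{W\ge1/a}\Big)^{1/q'}\le\frac Ca+Ca^2\Big(\frac{a^2}\Lambda\Big)^{\alpha/q'}.$$
Take $a$ to be a sufficiently small fixed positive power of $\Lambda$. Then the right side is at most $C/a$.

Let $X_s=P_{2-s}W_s(0)\le C\int\rho^2W_s$. We have shown that $\int_0^1\mathbb E\min(X_s,1)\,ds\le C/a$. The conditional mean of $X_1$ at time $s$ is $X_s+1-s$, so Jensen's inequality gives
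$$\mathbb E\min(X_1,1)\le\mathbb E\min(X_s,1)+1-s .$$
Averaging over $s\in[1-a^{-1/2},1]$ yields $\mathbb E\min(X_1,1)\le Ca^{-1/2}=Ct^c$. Finally, $P_tU_t(0)=tX_1$. ∎

**Proof of Theorem 2.** Let $L^+$ and $L^-$ be independent copies of $L$. For a bounded deterministic forcing $I(t)$, consider
$$\partial_tu=\Delta u+I(t)+\max(\sigma_n(u),0)\,\dot L^++\min(\sigma_n(u),0)\,\dot L^-,\qquad u(0)=0.\tag{4.1}$$
Since $\sigma_n$ is odd, changing the sign of $I$ changes the sign of $u$ in law.

Let $u$ be the solution with $I(t)=I_n(t):=(-1)^{\lfloor2^nt\rfloor}$. Let $U^+$ and $-U^-$ be the solutions with $I=1$ and $I=-1$. By uniqueness, $U^\pm$ is the process of Lemma 4.1 driven by $L^\pm$. In particular, $U^+$ and $U^-$ are independent. By comparison,
$$-U^-\le u\le U^+ .$$

Put $f(t)=\mathbb E|u(t,x)|$, which does not depend on $x$. Contraction gives $f(t)\le t$. Also $f(2^{-n})=2^{-n}$, because $u=U^+$ up to that time. We claim that
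$$f(2t)\ge2f(t)-Ct^{1+c}\qquad\text{for }t=2^{-k},\ 0\le k\le n.\tag{4.2}$$

Define
$$Y=|P_tu_t(0)|,\qquad\bar Y=P_t|u_t|(0)\ge Y,\qquad e=\mathbb E\big[\,|u(2t,0)|\ \big|\ \mathcal F_t\big].$$
Taking the conditional mean of $u(2t,0)$ gives $e\ge Y-t$.

For a second bound, restart (4.1) from zero at time $t$, with the same noises and forcing, and call the solution $\tilde u$. It is independent of $\mathcal F_t$. Since $I_n(t+\cdot)=\pm I_n$, we have $\mathbb E|\tilde u(2t,0)|=f(t)$. Contraction gives $\mathbb E[\,|u-\tilde u|(2t,0)\mid\mathcal F_t]\le\bar Y$. Hence $e\ge f(t)-\bar Y$.

Use the second bound when $\bar Y\le t$ and the first when $\bar Y>t$. In both cases,
$$e\ge Y+f(t)-2\min(\bar Y,t).\tag{4.3}$$

Let $X^\pm=P_tU_t^\pm(0)$ and $\delta=\mathbb E\min(X^+,t)$. Since $\bar Y\le X^++X^-$, we have $\mathbb E\min(\bar Y,t)\le2\delta$. Moreover,
$$\bar Y-Y=2\min\big(P_t(u_t)_+(0),\,P_t(u_t)_-(0)\big)\le2\min(X^+,X^-).$$
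Independence, Jensen's inequality and $\mathbb EX^-=t$ give $\mathbb E\min(X^+,X^-)\le\delta$. Since $\mathbb E\bar Y=f(t)$, it follows that $\mathbb EY\ge f(t)-2\delta$. Taking expectations in (4.3) gives $f(2t)\ge2f(t)-6\delta$. Lemma 4.1 now proves (4.2).

Divide (4.2) by $2t$ and sum over dyadic times, starting at $2^{-n}$. This gives $f(t)/t\ge1-Ct^c$ for $t=2^{-k}$, $0\le k\le n$. So there is a fixed $t_*>0$ with $f(t_*)\ge t_*/2$ for all large $n$.

The random measure $1_{u\ge0}N^++1_{u<0}N^-$ has compensator $dt\,dx\,\nu(dz)$, so it is Poisson. For the associated noise,
$$u=\int_0^tI_n+\mathcal I\sigma_n(u),\qquad\Big|\int_0^tI_n\Big|\le2^{-n}.$$
Apply Lemma 2.3 to $u$ and the zero solution. One of the two resulting solutions is nonzero. ∎

## 5. Symmetric noise: no Hölder exponent suffices

The noise is now symmetric. Because of the drift $b\equiv1$, solutions will stay very close to the level $t$. A coefficient supported on separated intervals of levels therefore switches the noise on and off in time.

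During an on-period, the difference of two solutions becomes very large on a sparse set. During the next off-period, the heat flow spreads it out. We show that each cycle doubles its size with high probability. Infinitely many cycles accumulate at $t=0$.

### 5.1 A lower bound for small moments

Fix $\beta\in(\alpha-1,1)$.

**Lemma 5.1.** *If $M=\iint H\,dL$ has a bounded clock $A$, then for every $m\in\mathbb R$,*
$$|m|^\beta+\mathbb EA^{\beta/\alpha}\le C\,\mathbb E|m+M|^\beta .$$

*Proof.* Write $M=Z_A$ by (F3), and let $\pi_s$ be the density of $Z_s$. The formula $|x|^{\alpha-1}=c\int(1-\cos\xi x)|\xi|^{-\alpha}d\xi$ gives
$$\mathbb E|x+Z_t|^{\alpha-1}-|x|^{\alpha-1}=c'\int_0^t\pi_s(x)\,ds\ge0 .$$
So $|m+Z|^{\alpha-1}$ is a submartingale. Put $Z^*=\sup_{s\le A}|Z_s|$. Doob's inequality with exponent $\beta/(\alpha-1)>1$ gives
$$|m|^\beta+\mathbb E(Z^*)^\beta\le C\,\mathbb E|m+Z_A|^\beta .$$
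Since $A$ is a stopping time,
$$\mathbb P\big(A>2a,\ Z^*\le\varepsilon a^{1/\alpha}\big)\le\mathbb P(A>a)\,\mathbb P\big(|Z_{2a}-Z_a|\le2\varepsilon a^{1/\alpha}\big)\le C\varepsilon\,\mathbb P(A>a).$$
Integrate against $d(a^{\beta/\alpha})$ and take $\varepsilon$ small. This gives $\mathbb EA^{\beta/\alpha}\le C\,\mathbb E(Z^*)^\beta$. ∎

### 5.2 One cycle

Since $\beta<1$, we can fix $\eta>0$ with $(1+2\eta)\beta+2\eta\le1$. For large $n$ define
$$R=n^{16/\eta},\qquad\Theta=R^{2+2\eta},\qquad S=R^{d(1+2\eta)},\qquad V=(\log n)^{2/\beta},$$
$$K=2^{\lfloor n/2\rfloor},\qquad\tau=e^{-\sqrt n},\qquad\Lambda=2^n\tau,\qquad\omega(x)=e^{-|x|/R}.$$
In rescaled units, a cycle lasts for time $\Theta$, and the noise is on for time $1$. Its coefficient has size $S$ and slope $V$. Constants do not depend on $n$. A quantity is *negligible* if it is $O(n^{-m})$ for every $m$.

The Rudin–Shapiro signs $\epsilon_k=\pm1$ satisfy $|\sum_{k=1}^K\epsilon_ke^{ik\xi}|\le\sqrt{2K}$ for all $\xi$ [Ru]. Put
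$$F(\xi)=K^{-1/2}\sum_{k=1}^K\epsilon_k\cos(k\xi/K),\qquad\Sigma(\xi)=S\,F(V\xi/S),\qquad\phi(w)=\min(V|w|,S).$$
Then $|F|\le\sqrt2$, and Bernstein's inequality gives $|F'|\le\sqrt2$. The mean of $|F(\xi+w)-F(\xi)|^2$ over a period is $K^{-1}\sum_k(1-\cos(kw/K))$. This is at least $c\min(w^2,1)$ for $|w|\le K$. Hence, for $r\in\{\beta,\alpha\}$,
$$|\Sigma(\xi+w)-\Sigma(\xi)|\le3\phi(w),\qquad\operatorname*{mean}_\xi|\Sigma(\xi+w)-\Sigma(\xi)|^r\ge c\,\phi(w)^r1_{|w|\le K}.\tag{5.1}$$

**Lemma 5.2.** *Let $Q$ be a unit cube with centre $x_Q$. Suppose $w=\mathcal I(H+G)$ on $[0,1]$, where $H$ and $G$ are bounded, $|H|\le2V|w|$, and*
$$\mathbb E\int_0^1\!\!\int e^{-\alpha\langle x-x_Q\rangle}|G|^\alpha\le Ce^{-c\sqrt n}.$$
*Then $\mathbb E\int_0^1\!\int_Q\min(|w|,1)$ is negligible, uniformly in $Q$, $H$ and $G$.*

*Proof.* Translate so that $x_Q=0$. Given $m$, take $k=n^m$ in Lemma 2.2. Choose $q$ so close to $\alpha$ that $\mu\le n^{1/4}$ for large $n$. By Lemma 2.1, $\|\mathcal IG\|_{q,1}\le a:=e^{-c\sqrt n/(2\alpha)}$ outside an event of negligible probability. So $\|w\|_{q,2}\le ke^\mu a$ outside an event of probability $O(n^{-m})$. The quantity $ke^\mu a$ is negligible. ∎

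**Proposition 5.3.** *Let $y_1^0,y_2^0$ be deterministic functions and put $w^0=y_1^0-y_2^0$. Assume that*

1. $\int\omega\,(|y_1^0|+|y_2^0|)\le e^{\sqrt n}$;
2. $|P_sw^0(x)|\ge1$ *on at least three quarters of* $[0,1]\times\{|x|\le R\}$.

*Let $y_i=P_sy_i^0+\mathcal I\big(1_{s\le1}\Sigma(\Lambda s+y_i)\big)$ and $w=y_1-y_2$. Then*
$$\mathbb P\big(|w(t,x)|\le3\big)\le Cn^{-2}\qquad\text{for }\Theta\le t\le2\Theta,\ |x|\le\sqrt\Theta .$$

*Proof.* Put $H=1_{s\le1}[\Sigma(\Lambda s+y_1)-\Sigma(\Lambda s+y_2)]$ and write $\phi=\phi(w)$. Then $w=P_tw^0+\mathcal IH$ and $|H|\le3\phi\le3S$. The clock of $\mathcal IH(t,x)$ is
$$A(t,x)=\int_0^t\!\!\int p_{t-s}(x-z)^\alpha|H(s,z)|^\alpha\,dz\,ds .$$

**Step 1: averaging over the phase.** We show that, for $r\in\{\beta,\alpha\}$ and $t\le1$,
$$\int_0^t\!\!\int\omega\,\mathbb E\phi^r\le C\int_0^t\!\!\int\omega\,\mathbb E|H|^r+1.\tag{5.2}$$
The map $s\mapsto\Sigma(\Lambda s)$ has period $h=2\pi KS/(V\Lambda)=2^{-n/2+o(n)}$. Let $0\le s'\le h$. Assumption 1, heat-kernel smoothing and (2.2) give
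$$\int_0^1\!\!\int\omega\,\mathbb E|y_i(s+s',x)-y_i(s,x)|\,dx\,ds\le2^{-cn}.$$
Shift time by $s'$ in $\int_0^t\!\int\omega\,\mathbb E|H|^r$. Up to a negligible error, this replaces $H(s,x)$ by
$$\Sigma\big(\Lambda(s+s')+y_1(s,x)\big)-\Sigma\big(\Lambda(s+s')+y_2(s,x)\big).$$
Now average over $s'\in[0,h]$ and use (5.1). The omitted contribution of $\{|w|>K\}$ is at most $S^rK^{-1}\int_0^1\!\int\omega\,\mathbb E|w|$, which is negligible. This proves (5.2).

**Step 2: a lower bound for the clock.** We show that
$$\int_0^1\!\!\int\omega\,\mathbb E|H|^\alpha\ge cS^{\alpha-\beta}R^d.\tag{5.3}$$
Fix $t\le1$ and $x$. Write $m=P_tw^0(x)$, $M=\mathcal IH(t,x)$ and $A=A(t,x)\le CS^\alpha$. We claim that
$$\min(1,|m|^\beta)+\mathbb EA^{\beta/\alpha}\le CV^{-\beta}\mathbb E\phi^\beta+CS^{\beta-\alpha}\big(\mathbb E\phi^\alpha+\mathbb EA\big).\tag{5.4}$$
By (F1), we can choose $C_0\ge2$ with $\mathbb P(|M|>C_0S/2)\le1/2$.

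If $|m|>C_0S$, then $\mathbb E\phi^\alpha\ge S^\alpha/2$. The left side of (5.4) is at most $CS^\beta$, so (5.4) holds.

If $|m|\le C_0S$, separate the cases $|w|\le S/V$, $S/V<|w|\le2C_0S$ and $|w|>2C_0S$. This gives
$$|w|^\beta\le V^{-\beta}\phi^\beta+CS^{\beta-\alpha}\phi^\alpha+|2M|^\beta1_{|M|>C_0S}.$$
By (F1), the last term has expectation at most $CS^{\beta-\alpha}\mathbb EA$. Lemma 5.1 now gives (5.4).

Let $k_s(z)=s^{-d/2}1_{|z|\le\sqrt s}$. For $s\le1$ we have $k_s\le Cp_s^\alpha$, so Hölder's inequality gives
$$A^{\beta/\alpha}\ge c\int_0^t\!\!\int k_{t-s}(x-z)|H|^\beta\,dz\,ds,\qquad\text{and hence}\qquad\int\omega\,\mathbb EA^{\beta/\alpha}dx\ge c\int_0^t\!\!\int\omega\,\mathbb E|H|^\beta .$$
Define
$$\Phi(t)=R^d+\int_0^t\!\!\int\omega\,\mathbb E\phi^\beta,\qquad e(t)=\int\omega\,(\mathbb E\phi^\alpha+\mathbb EA)\,dx .$$
By assumption 2, $\int\omega\min(1,|P_tw^0|^\beta)\ge cR^d$ on a set of times of measure at least $1/2$. For almost every such $t$, integrating (5.4) against $\omega$ and using (5.2) gives
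$$c\,\Phi(t)\le V^{-\beta}\Phi'(t)+S^{\beta-\alpha}e(t).$$
Divide by $\Phi$ and integrate over these times. Since $R^d\le\Phi\le CS^\beta R^d$ and $V^\beta=\log^2n$, we get
$$\frac c2\le\frac C{\log n}+S^{\beta-\alpha}R^{-d}\int_0^1e(t)\,dt .$$
Finally, (5.2) and (2.1) give $\int_0^1e\le C\int_0^1\!\int\omega\,\mathbb E|H|^\alpha+1$. This proves (5.3).

**Step 3: concentration of the clock.** Now fix $(t,x)$ as in the proposition and let $A=A(t,x)$. Put $a=\Theta^{-d\alpha/2}S^\alpha\ge1$.

The region $|z|>\sqrt\Theta=R^{1+\eta}$ contributes negligibly to (5.3). On its complement, $p_{t-s}(x-z)\ge c\,\Theta^{-d/2}$ for $s\le1$. By the choice of $\eta$,
$$\mathbb EA\ge c\,a\,S^{-\beta}R^d\ge c\,aR^{2d\eta}.\tag{5.5}$$

Write $A=\sum_QA_Q$, where $A_Q$ is the contribution of $z\in Q$ and $Q$ runs over the unit lattice cubes. Let $y_i^Q$ solve the equation for $y_i$ with the noise switched off outside the $R^\eta$-neighbourhood of $Q$. Define $A'_Q$ like $A_Q$, with $y_i^Q$ in place of $y_i$, and put $A'=\sum_QA'_Q$.

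Lemma 5.2 applies to $y_i-y_i^Q$, with $|G|\le2S$ and $G=0$ on that neighbourhood. Since $\sum_Q\sup_{s\le1,\,z\in Q}p_{t-s}(x-z)^\alpha\le C$, it follows that $\mathbb E|A-A'|$ is negligible.

We have $0\le A'_Q\le Ca$. The variables $A'_Q$ and $A'_{Q'}$ are independent when the cubes are more than $2R^\eta$ apart. Hence $\operatorname{Var}A'\le CR^{d\eta}a\,\mathbb EA'$. Together with (5.5), this gives
$$\mathbb E\,|A/\mathbb EA-1|\le CR^{-d\eta/2}\le Cn^{-8}.\tag{5.6}$$

**Step 4: conclusion.** By (F3) and scaling, $(\mathbb EA)^{-1/\alpha}w(t,x)=m'+Z_{A/\mathbb EA}$ for a constant $m'$ and a symmetric stable process $Z$. By (5.5), $3(\mathbb EA)^{-1/\alpha}\le n^{-2}$. So $|w(t,x)|\le3$ forces one of the events
$$|A/\mathbb EA-1|>n^{-6},\qquad\sup_{|s-1|\le n^{-6}}|Z_s-Z_1|>n^{-2},\qquad|m'+Z_1|\le2n^{-2}.$$
Each has probability at most $Cn^{-2}$. This follows from (5.6), (F1) and the boundedness of the density of $Z_1$, respectively. ∎

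### 5.3 Proof of Theorem 3

**The coefficient.** We now attach the index $n$ to the parameters. Put $t_n=\sum_{j>n}\Theta_j\tau_j$. Then $t_n\downarrow0$, $t_{n-1}-t_n=\Theta_n\tau_n$ and $t_{n-1}\le n^C\tau_n$.

Let $\chi_n$ be the piecewise linear cutoff that vanishes outside $[t_n,t_n+\tau_n]$ and equals $1$ on $[t_n+\tau_n^2,\,t_n+\tau_n-\tau_n^2]$. For a large $n_0$, define
$$\hat\sigma_n(u)=2^{-n}\tau_n^{\gamma_c-1}\,\Sigma_n\big(2^n(u-t_n)\big),\qquad\sigma=\sum_{n\ge n_0}\chi_n\hat\sigma_n .$$
The $n$-th term is bounded by $2s_n$, where $s_n:=2^{-n}\tau_n^{\gamma_c-1}S_n=2^{-n+o(n)}$. Its Lipschitz constant is at most $2^{o(n)}$. Hence its $\gamma$-Hölder norm is at most $2^{-(1-\gamma)n+o(n)}$. So $\sigma$ is Hölder of every order $\gamma<1$, and it has compact support.

Let $\sigma^J$ be the partial sum over $n_0\le n\le J$, which is Lipschitz. Let $u_1$ and $u_2$ solve (1.1) with $b\equiv1$, coefficient $\sigma^J$ and the same noise, started from the constants $0$ and $-2^{-J}$. By Lemma 2.3, it suffices to prove that for some $n_0$ and all $J\ge n_0$,
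$$\mathbb P\big(|u_1-u_2|(t_{n_0-1},0)\ge2^{1-n_0}\big)\ge\tfrac12.\tag{5.7}$$
Below, $n_0\le n\le J$. Constants do not depend on $n$, $J$ or the sufficiently large number $n_0$.

**The solutions stay near the level $t$.** Let $v_i=u_i-t$. For $t\le t_{n-1}$ and $v\in\mathbb R$,
$$|\sigma^J(t+v)|\le C\big(s_n+\min(v^2,1)\big).\tag{5.8}$$
Indeed, the terms of $\sigma^J$ have disjoint supports, and those with index $j\ge n-1$ are bounded by $Cs_n$. A term with $j\le n-2$ vanishes unless $v\ge\tau_{j+1}$, and $s_j\le\tau_{j+1}^2$.

Define
$$\psi=\sup_{t\le t_{n-1}}\ \sup_{x}\ \sup_{\ell>0}\ \ell^\alpha\,\mathbb P(|v_i(t,x)|>\ell).$$
This is finite by (F1), and $\mathbb E\min(v_i^2,1)^\alpha\le C\psi$. By (F1) and (5.8),
$$\psi\le C2^{-\alpha n}+Ct_{n-1}^{\alpha(1-\gamma_c)}(s_n^\alpha+\psi).$$
For $n_0$ large, the last $\psi$ can be absorbed. Using $t_{n-1}\le n^C\tau_n$, we obtain
$$\psi\le n^C2^{-\alpha n}.\tag{5.9}$$

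**Comparison with one cycle.** Drop the index $n$ from the parameters, and put
$$\tilde y_i(s,x)=2^nv_i(t_n+\tau s,\sqrt\tau x),\qquad0\le s\le\Theta .$$
Continue $\tilde y_i$ by the heat flow for $s>\Theta$, and let $y_i^0=\tilde y_i(0,\cdot)$. By scaling,
$$\tilde y_i=P_sy_i^0+\mathcal I\big(1_{s\le1}\Sigma(\Lambda s+\tilde y_i)+G_i\big),\qquad G_i=2^n\tau^{1-\gamma_c}\big[\sigma^J(u_i)-1_{s\le1}\hat\sigma_n(u_i)\big]1_{s\le\Theta}.$$

Let $D$ be the set of $s$ within $2\tau$ of $\{0,1,\Theta\}$. If $s\notin D$ and $|v_i|\le\tau^2$, the bracket vanishes. Since $s_n\le\tau^4$, (5.8) shows that the bracket is at most $C(s_n1_D(s)+\min(v_i^2,1))$ in absolute value. By (5.9),
$$\mathbb E|G_i(s,x)|^\alpha\le n^C\big(1_D(s)+\tau^{\alpha(1-\gamma_c)}\big).\tag{5.10}$$

Let $y_i$ solve the equation of Proposition 5.3 with data $y_i^0$ and the same rescaled noise. By (5.10) and Lemma 5.2, $\mathbb E\int_0^1\!\int_Q\min(|\tilde y_i-y_i|,1)$ is negligible, uniformly in $Q$. Combining this with (5.10), the expected clock of the stochastic integral $(\tilde y_i-y_i)(t,x)$ is negligible for $t\in[\Theta,2\Theta]$. By (F1), so is $\mathbb P(|\tilde y_i-y_i|(t,x)>1/2)$.

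**Iteration.** Let $E_n\in\mathcal F_{t_n}$ be the event that $y_1^0,y_2^0$ satisfy assumption 2 of Proposition 5.3. By (5.9), $\mathbb E|y^0_i(x)|\le n^C$, so assumption 1 fails with negligible probability. Apply Proposition 5.3 conditionally on $\mathcal F_{t_n}$, and use the comparison above. This gives
$$\mathbb P\big(E_n\cap\{|\tilde y_1-\tilde y_2|(t,x)<2\}\big)\le Cn^{-2}\qquad\text{for }\Theta\le t\le2\Theta,\ |x|\le\sqrt\Theta.\tag{5.11}$$

In these coordinates, $E_{n-1}$ says that $|\tilde y_1-\tilde y_2|\ge2$ on at least three quarters of the cylinder
$$\big[\Theta,\ \Theta+\tau_{n-1}/\tau_n\big]\times\big\{|x|\le R_{n-1}\sqrt{\tau_{n-1}/\tau_n}\big\}.$$
Since $\tau_{n-1}/\tau_n\to1$, this cylinder lies in the range of (5.11). Fubini's theorem and Markov's inequality give $\mathbb P(E_n\setminus E_{n-1})\le Cn^{-2}$ for $n>n_0$.

The coefficient $\sigma^J$ vanishes on $(-\infty,t_J]$. So $u_1=t$ and $u_2=t-2^{-J}$ up to time $t_J$, and $E_J$ holds almost surely. Summing over $n$ gives $\mathbb P(E_{n_0}^c)\le C/n_0$. Finally, apply (5.11) with $n=n_0$ at the point $(\Theta,0)$. For $n_0$ large, this proves (5.7), and with it Theorem 3. ∎
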